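# Minimal symplectic four-manifolds are irreducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gompf's conjecture that every closed minimal symplectic four-manifold is irreducible, with no hypothesis on the fundamental group. More generally, in any connected sum decomposition of a closed symplectic four-manifold, one summand is simply connected and negative definite. The proof uses the Seiberg–Witten equations on an infinite covering space.

## 1. Introduction

Manifolds are smooth, connected and oriented. A closed four-manifold is *irreducible* if in each of its connected sum decompositions one summand is a homotopy sphere. A symplectic four-manifold is *minimal* if it contains no symplectically embedded sphere of square $-1$. Gompf [G] conjectured that closed minimal symplectic four-manifolds are irreducible.

### Previous results

Let $X\cong X_1\#X_2$ be a closed symplectic four-manifold. To my knowledge, the best previous results are the following.

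* **(K1)** One summand has $b^+=0$, and its fundamental group has no non-trivial finite quotient (Kotschick–Morgan–Taubes [KMT]).
* **(K2)** If $X$ is minimal, one summand is an integral homology sphere whose fundamental group has no non-trivial finite quotient. This is due to Kotschick [Ko1, Ko2] for $b^+(X)>1$, and to Hamilton–Kotschick [HK] for $b^+(X)=1$.

These results prove the conjecture when $\pi_1(X)$ is residually finite. However, as noted in [Ko1], there is a homology four-sphere $N$ whose fundamental group is Higman's infinite group without non-trivial finite quotients. The manifold $K3\#N$ has the Seiberg–Witten invariants of $K3$ and no non-trivial finite cover. The earlier methods do not decide whether it is symplectic.

### New results

**Theorem A.** *If a closed symplectic four-manifold is diffeomorphic to $X_1\#X_2$, then one of the $X_i$ is simply connected and has $b^+=0$.*

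In particular, $K3\#N$ is not symplectic.

**Theorem B.** *Every closed minimal symplectic four-manifold is irreducible.*

Replacing "homotopy sphere" by "$S^4$" here would prove the smooth Schoenflies conjecture, because a connected summand of $S^4$ is a summand of every four-manifold.

Theorem A is the case $Y=S^3$ of the next result. A *spherical space form* is a quotient $S^3/\Lambda$ by a finite subgroup $\Lambda\subset SO(4)$ acting freely.

**Theorem C.** *Let $X=X_1\cup_YX_2$ be a closed symplectic four-manifold split along a spherical space form. After renumbering, $b^+(X_2)=0$ and $\pi_1(X_2)$ is normally generated by the image of $\pi_1(Y)$.*

Section 7 uses Theorem B to extend the other theorem of [Ko1], on irreducible manifolds that are not almost complex.

All these results come from a theorem about open manifolds. A symplectic manifold $(V,\omega)$ has *bounded geometry* if it has a complete compatible metric of positive injectivity radius for which the curvature, $\omega$, and all their covariant derivatives are bounded. Call $\omega$ *truncatable* if, for every compact $L\subset V$, some closed compactly supported 2-form equals $\omega$ on $L$.

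**Theorem D.** *Let $(V,\omega)$ be a non-compact symplectic four-manifold of bounded geometry, with $\omega$ truncatable. If $W\subset V$ is a compact domain whose boundary is a spherical space form, then $b^+(W)=0$.*

### Method and credits

The passage to a cover is the trick of [KMT], where the cover has to be finite. The energy identity in Section 3 is a form of Taubes's argument [T]. The framework for the equations on symplectic ends comes from Kronheimer–Mrowka [KM1], who treat asymptotically flat ends. Zhang [Z] treats ends of bounded geometry on which $\omega$ has a bounded primitive. Lisca [L] combined [KM1] with splittings of positive scalar curvature. Section 6 adapts the usual proof of the connected sum vanishing theorem; compare [S].

The ends of our covers are neither asymptotically flat nor exact. They may contain infinitely many closed holomorphic curves of the same area, so energy might escape to infinity. The main new steps are that truncatability prevents this (Proposition 5.1), and that the relevant covers are truncatable (Lemma 2.1).

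Besides (K2) and standard elliptic theory, we use the following known fact.

* **(K3)** If a closed symplectic four-manifold is split along a spherical space form, one side has $b^+=0$.

This combines Taubes's non-vanishing theorem [T] with the vanishing of the Seiberg–Witten invariants when both sides have $b^+>0$. For the latter see [S] when $Y=S^3$, and for example [B] in general.

## 2. Reduction to Theorem D

Let $X=X_1\cup_YX_2$ be as in Theorem C. Since $Y$ is a rational homology sphere, (K3) lets us assume
$$b^+(X_1)=b^+(X)>0,\qquad b^+(X_2)=0.$$
Put
$$\Gamma=\pi_1(X)/\langle\!\langle\pi_1X_1\rangle\!\rangle=\pi_1(X_2)/\langle\!\langle\pi_1Y\rangle\!\rangle .$$
Let $p:V\to X$ be the regular cover with group $\Gamma$. The preimage of $X_1$ consists of $|\Gamma|$ disjoint copies of $X_1$. Let $W$ be one of them.

**Lemma 2.1.** *The form $p^*\omega$ is truncatable.*

*Proof.* Summation over fibres defines $p_*:H^2_c(V;\mathbb R)\to H^2(X;\mathbb R)$. Its image $I$ contains all classes supported in the interior of $X_1$, and hence a maximal positive definite subspace. So $I^\perp$ is negative definite, and $H^2(X;\mathbb R)=I\oplus I^\perp$.

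Write $[\omega]=p_*[\tau]+[\nu]$ with $\tau$ closed and compactly supported and $[\nu]\in I^\perp$. For every closed compactly supported 2-form $\kappa$ on $V$,
$$\int_Vp^*\nu\wedge\kappa=\int_X\nu\wedge p_*\kappa=0.$$
By Poincaré duality $p^*\nu$ is exact. Therefore
$$p^*\omega=\sum_{\gamma\in\Gamma}\gamma^*\tau+d\lambda$$
for some 1-form $\lambda$. Given a compact $L$, keep only the finitely many terms of the sum whose supports meet $L$, and multiply $\lambda$ by a compactly supported function equal to $1$ near $L$. ∎

*Proof of Theorems A, B and C, assuming Theorem D.* If $\Gamma$ is finite and non-trivial, then $V$ is closed and symplectic, and both $W$ and its complement have $b^+>0$. This contradicts (K3).

If $\Gamma$ is infinite, then $V$ is non-compact, and it has bounded geometry for a metric pulled back from $X$. Lemma 2.1 and Theorem D give $b^+(W)=0$, again a contradiction.

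So $\Gamma=1$, which proves Theorems C and A. If $X$ is minimal, the homology sphere in (K2) must be the summand with $b^+=0$. It is simply connected by Theorem A, so it is a homotopy sphere. ∎

Sections 3–6 prove Theorem D, and $(V,\omega)$ and $W$ are now as in that theorem.

## 3. The standard equations

### Notation

We use the conventions of [KM2]. The canonical spin$^c$ structure has a unit section $u$ of $S^+$. Clifford multiplication $\rho(\omega)$ equals $-2i$ on $\mathbb Cu$ and $2i$ on $u^\perp$. There is a unique spin$^c$ connection $A_0$ with $\nabla_{A_0}u\perp u$, and $d\omega=0$ implies $D_{A_0}u=0$ [T]. Write spinors as $\Phi=\alpha u+\beta$ with $\beta\perp u$. Hermitian products are linear in the first variable.

Fix $k\ge4$. A *configuration* is a pair $c=(a,\Phi)$, where $a$ is an imaginary 1-form and $(a,\Phi-u)\in L^2_k$. The gauge group $\mathcal G$ consists of the maps $h:V\to S^1$ with $h-1\in L^2_{k+1}$. It acts by $h\cdot c=(a-h^{-1}dh,h\Phi)$.

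Bounded geometry gives the usual Sobolev embedding and multiplication theorems, and $L^2_k$ sections tend to zero at infinity. Call a smooth configuration *trivial at infinity* if it equals $(0,u)$ outside a compact set. Such configurations are dense.

Let $D_a$ be the Dirac operator of $A_0+a$. Put $F=da$ and $f=\rho(F^+)$. Give traceless Hermitian endomorphisms of $S^+$ the inner product $\operatorname{tr}(ff')$, so that $|f|^2=4|F^+|^2$. A subscript $0$ on an endomorphism denotes its traceless part. The Seiberg–Witten map is
$$\mathcal F(a,\Phi)=\big(D_a\Phi,\ f-(\Phi\Phi^*)_0+\mu\big)\in L^2_{k-1},\qquad \mu=(uu^*)_0 .$$
Its zeros are called *solutions*. We set
$$\|\mathcal F\|^2=\int\Big(|D_a\Phi|^2+\tfrac12|f-(\Phi\Phi^*)_0+\mu|^2\Big).$$

Write $\nabla_{A_0+a}=\nabla+B$, where the unitary connection $\nabla$ preserves $\mathbb Cu\oplus u^\perp$ and $B$ is off-diagonal. Then $B$ is independent of $a$, and $\nabla(\alpha u)=(d\alpha+a\alpha)\otimes u$. The Weitzenböck formula becomes
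$$D_a^*D_a=\nabla^*\nabla+f+P,\qquad P=P_1\nabla+P_0,\qquad P_1\nabla=-2\sum_jB_j\nabla_j. \tag{1}$$
The bundle maps $P_1,P_0$ are bounded and independent of $a$. The operator $P$ is formally self-adjoint, since the other terms are. Applying (1) to $u$ with $a=0$ gives $P_0u=0$.

Multiplying the metric and $\omega$ by a constant $\ell^2$ multiplies $|P_1|$ by $\ell^{-1}$ and $|P_0|$ by $\ell^{-2}$. **We rescale once so that both operator norms are at most $1/8$ everywhere.**

Define the gauge-invariant energy density
$$v=|\nabla\Phi|^2+(1-|\alpha|^2)^2+|\beta|^2 .$$

We also need *twisted* configurations. For these, the spinor bundles are tensored with a Hermitian line bundle with unitary connection $b$, where the bundle and connection are trivialised outside a compact set. The definitions are the same, with $F=F_b+da$, and with the condition $\Phi-u\in L^2_k$ imposed outside that compact set.

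### The energy inequality

**Lemma 3.1.** *Every configuration, possibly twisted, satisfies*
$$\frac14\int_Vv\ \le\ \|\mathcal F(a,\Phi)\|^2+\int_ViF_b\wedge\omega .$$

*Proof.* Both sides are continuous in the $L^2_k$ topology, so we may assume that the configuration is trivial at infinity. Put
$$q_a(\Phi)=\int\big(|D_a\Phi|^2-\langle f\Phi,\Phi\rangle\big).$$
Since $P$ is self-adjoint, $P_1$ is off-diagonal and $P_0u=0$, formula (1) gives
$$
\begin{aligned}
q_a(\Phi)&=\int\Big(|\nabla\Phi|^2+2\operatorname{Re}\langle P_1\nabla(\alpha u),\beta\rangle+\operatorname{Re}\langle P_0\beta,\beta\rangle\Big)\\
&\ge\int\Big(\tfrac78|\nabla\Phi|^2-\tfrac14|\beta|^2\Big).
\end{aligned}\tag{2}
$$
Expanding the square gives
$$\|\mathcal F\|^2=q_a(\Phi)+\int\Big(\tfrac12|f|^2+\tfrac12|(\Phi\Phi^*)_0-\mu|^2+\langle f,\mu\rangle\Big). \tag{3}$$
Pointwise, we have
$$|(\Phi\Phi^*)_0-\mu|^2=\tfrac12(1-|\alpha|^2+|\beta|^2)^2+2|\alpha|^2|\beta|^2\ge\tfrac12(1-|\alpha|^2)^2+|\beta|^2, \tag{4}$$
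$$\langle f,\mu\rangle\,\mathrm{vol}=\langle fu,u\rangle\,\mathrm{vol}=-iF\wedge\omega. \tag{5}$$
Finally, $\int da\wedge\omega=0$ because $a$ has compact support. Combining (2)–(5) proves the lemma. ∎

The linearised equations with gauge fixing define the elliptic operator
$$\mathcal D_c(\dot a,\phi)=\big(d\mathcal F_c(\dot a,\phi),\ d^*\dot a-i\operatorname{Im}\langle\phi,\Phi\rangle\big),\qquad \mathcal D_c:L^2_k\to L^2_{k-1}.$$

**Lemma 3.2.** *Modulo $\mathcal G$, the only untwisted solution is $c_0=(0,u)$. The operator $\mathcal D_{c_0}$ is invertible.*

*Proof.* By Lemma 3.1, a solution has $v=0$. So $\beta=0$, $|\alpha|=1$ and $a=-\alpha^{-1}d\alpha$. Thus $\alpha\in\mathcal G$, and the solution is $\alpha\cdot c_0$.

Write $D=D_{A_0}$. Identify $\dot a$ isometrically with $\xi=\rho(\dot a)u\in S^-$. Identify $(f',z)\in i\mathfrak{su}(S^+)\oplus i\mathbb R$ with $(f'+z)u\in S^+$. Using $Du=0$, we compute
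$$D^*\xi=\rho(d^+\dot a)u+(d^*\dot a)u+P_1(\dot a\otimes u),$$
$$(u\phi^*+\phi u^*)_0\,u=\phi-i\operatorname{Im}\langle\phi,u\rangle u .$$
After ordering the target as $S^+\oplus S^-$, the operator $\mathcal D_{c_0}$ therefore becomes
$$(\phi,\xi)\longmapsto T(\phi,\xi)-(P_1(\dot a\otimes u),0),\qquad T(\phi,\xi)=(D^*\xi-\phi,\ D\phi+\xi).$$
By completeness and bounded geometry, $T$ is self-adjoint on $L^2$ with domain $L^2_1$. Moreover
$$\|T(\phi,\xi)\|^2=\|D\phi\|^2+\|D^*\xi\|^2+\|\phi\|^2+\|\xi\|^2 .$$
So $T$ is invertible, and its inverse has $L^2$ operator norm at most $1$. The remaining term has norm at most $1/8$. Hence $\mathcal D_{c_0}:L^2_1\to L^2$ is invertible. Uniform elliptic estimates give the same conclusion for $L^2_k\to L^2_{k-1}$. ∎

## 4. Changing the equations on a compact set

Let $Y=\partial W=S^3/\Lambda$ and $E=V\setminus\operatorname{int}W$. Fix a collar $Y\times[0,4]\subset E$ of $Y=Y\times\{0\}$, and put $E_j=E\setminus(Y\times[0,j))$. Cap off the two sides with cones $C_\pm\cong B^4/\Lambda$:
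$$M=W\cup_YC_+,\qquad Z=C_-\cup_YE .$$
Only $\Lambda=1$ is needed for Theorems A and B, and then $M$ and $Z$ are manifolds. In general they are orbifolds with one cone point each, near which we work with $\Lambda$-invariant objects on $B^4$.

The spin$^c$ structure extends over the cones. Indeed, its determinant line on $Y$ has a flat connection, since $H^2(Y;\mathbb R)=0$. On a flat punctured cone this gives a flat spin$^c$ connection. Its pullback to $B^4\setminus0$ is trivialised by parallel sections, so it extends equivariantly over $0$.

A *datum* on $V$, $Z$ or $M$ consists of a smooth metric, reference spin$^c$ connection $A_0$, and section $\mu$ of $i\mathfrak{su}(S^+)$. On $V$ and $Z$ we require it to agree over $E$ with the *standard datum* of Section 3. Spinor bundles for different metrics are identified in the usual way.

Each datum defines $\mathcal F$ and $\mathcal D_c$ by the same formulas. Configurations are untwisted and locally $L^2_k$. On $V$ and $Z$ they satisfy $(a,\Phi-u)|_E\in L^2_k$.

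The usual construction of the moduli space applies on $V$ and $Z$, as in [KM1]. The two points affected by non-compactness are checked as follows.

* We have $|\Phi|\ge1/2$ outside a compact set. So $\mathcal G$ acts freely, and $d^*d+|\Phi|^2:L^2_{k+1}\to L^2_{k-1}$ is coercive and invertible. The implicit function theorem then gives local slices.
* If $c_n$ and $h_n\cdot c_n$ converge, then $h_n^{-1}dh_n$ and $(h_n-1)\Phi_n$ converge in $L^2_k$. So a subsequence of $h_n$ converges in $\mathcal G$, and the action is proper.

The quotient is thus a Hausdorff Banach manifold. By elliptic regularity in the slice through a nearby smooth configuration, every solution is gauge equivalent to a smooth one. We always use smooth representatives.

**Lemma 4.1.** *On each of $V$, $Z$ and $M$, the operator $\mathcal D_c$ is Fredholm, with index independent of $c$ and of the datum. These indices satisfy*
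$$\operatorname{ind}V=0,\qquad \operatorname{ind}M+\operatorname{ind}Z=-1 .$$

*Proof.* The Fredholm property is standard on $M$. Over $E$, the difference $\mathcal D_c-\mathcal D_{c_0}$ is multiplication by an $L^2_k$ section, which is compact from $L^2_k$ to $L^2_{k-1}$. Patching $\mathcal D_{c_0}^{-1}$ with a parametrix over the compact part gives a two-sided inverse modulo compact operators. The index is constant by homotopy invariance, and $\operatorname{ind}V=0$ by Lemma 3.2.

The last formula is excision. With $N=Y\times[-1,1]$, write
$$V\sqcup S^4/\Lambda=(W\cup N\cup E)\sqcup(C_-\cup N\cup C_+),$$
$$M\sqcup Z=(W\cup N\cup C_+)\sqcup(C_-\cup N\cup E).$$
Choose the operators to agree on corresponding pieces and on all copies of $N$. A section over the two necks is a pair of sections over $N$. Rotate this pair through an angle increasing from $0$ to $\pi/2$ along $N$. Together with a sign on one outer piece, this identifies the Sobolev spaces of the two disjoint unions.

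Under this identification the operators differ by a compactly supported term of order zero. Hence
$$\operatorname{ind}M+\operatorname{ind}Z=\operatorname{ind}V+\operatorname{ind}(S^4/\Lambda).$$
On $S^4/\Lambda$ take the round metric, the flat determinant connection, and $\Phi=0$. The Dirac operator is invertible by the Lichnerowicz formula, and $d^+\oplus d^*$ has index $-1$. ∎

**Lemma 4.2.** *Fix a datum on $V$, $Z$ or $M$, and a small ball $U$ away from $E$ and the cone points. After a generic smooth perturbation of $\mu$ supported in $\overline U$, the operator $\mathcal D_c$ is onto at every solution with $\Phi\not\equiv0$. The corresponding parametrised transversality holds for paths of data, relative to regular endpoints. If $b^+(W)>0$, a generic such perturbation on $M$ has no solution with $\Phi\equiv0$.*

*Proof.* Use a separable Banach space of smooth perturbations that is dense in $L^2(U)$. Suppose $(\psi,\eta)\in L^2$ is orthogonal to these perturbations and to the image of $d\mathcal F_c$. Then $\mathcal D_c^*(\psi,\eta,0)=0$ and $\eta|_U=0$.

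Varying $a$ in $U$ shows that $\psi=0$ on $U\cap\{\Phi\ne0\}$. This open set is non-empty, by unique continuation for $\Phi$. Unique continuation for the Dirac-type operator $\mathcal D_c^*$ now gives $(\psi,\eta)=0$. The Sard–Smale theorem, together with the invertibility of $d^*d+|\Phi|^2$, proves the first two assertions.

A solution on $M$ with $\Phi\equiv0$ has $\rho(d^+a)=-\mu$. This forces $\rho^{-1}\mu$ to be orthogonal to the self-dual harmonic forms. Since $b^+(M)=b^+(W)>0$, there is a non-zero such form, and it cannot vanish identically on $U$. So this condition fails generically. ∎

**Lemma 4.3.** *Every solution on $V$ satisfies*
$$\sup_V|\Phi|+\int_V|F|^2+\int_{E_1}v\le C .$$
*The constant depends on the datum only through upper bounds for $\operatorname{vol}(W)$ and for the sup norms of the scalar curvature, the determinant curvature of $A_0$, and $\mu$.*

*Proof.* Since $|\Phi|\to1$ at infinity, either $|\Phi|\le1$ everywhere or $|\Phi|$ attains its maximum. At a maximum, the Weitzenböck formula gives $\frac12|\Phi|^4\le C|\Phi|^2$. This gives a bound $|\Phi|\le C_0$.

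Now take any configuration that is trivial at infinity and has $|\Phi|\le C_0+1$. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_2=0$ near $W$ and $\chi_2=1$ on $E_1$. Then
$$q_a(\Phi)=q_a(\chi_1\Phi)+q_a(\chi_2\Phi)-\int(|d\chi_1|^2+|d\chi_2|^2)|\Phi|^2 .$$
The Weitzenböck formula gives $q_a(\chi_1\Phi)\ge-C$. Inequality (2) applies to $\chi_2\Phi$, which is supported where the datum is standard. So
$$q_a(\Phi)\ge\int_{E_1}\Big(\tfrac78|\nabla\Phi|^2-\tfrac14|\beta|^2\Big)-C .$$

Since $H^2(Y;\mathbb R)=0$, there is a fixed closed 2-form $\Omega$ that vanishes on $W$ and equals $\omega$ on $E_1$. By Stokes's theorem,
$$\int\langle f,\mu\rangle=\int\big(\langle f,\mu\rangle\mathrm{vol}+iF\wedge\Omega\big)\ge-C\|F\|_{L^2},$$
because the last integrand vanishes on $E_1$ by (5). Also $\int F\wedge F=0$, so $\frac12\int|f|^2=\int|F|^2$.

Identity (3) holds for every datum. Using (4) on $E_1$, we obtain
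$$\|F\|_{L^2}^2+\frac14\int_{E_1}v\le\|\mathcal F\|^2+C+C\|F\|_{L^2}.$$
By density this also holds for our solution, where $\mathcal F=0$. ∎

We record two standard tools.

**Local compactness.** Suppose the data converge smoothly on an open set, and the solutions have $\sup|\Phi|$ and $\|F\|_{L^2}$ bounded there. Then over any compact subset they can be gauge transformed to be bounded in every $C^j$; compare [KM2, §5].

Indeed, on a slightly larger compact domain, Coulomb–Neumann gauge with bounded harmonic part bounds $a$ in $L^2_1$. The pointwise bound on $d^+a$ gives interior $L^p_1$ bounds for all finite $p$, and one bootstraps. For balls of a fixed small radius centred in $E_2$, bounded geometry makes the bounds independent of the centre.

**Patching over a collar.** Suppose a sequence converges modulo gauge on each of two regions that overlap in a collar of $Y$. Then a subsequence converges modulo gauge on their union. Indeed, $H^1(Y;\mathbb Z)=0$, so the transition functions have logarithms. Suitably normalised, these converge along a subsequence, and they can be cut off.

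## 5. Energy does not escape to infinity

**Proposition 5.1.** *Let $c_n$ be solutions on $V$, for data satisfying the bounds of Lemma 4.3 uniformly. After passing to a subsequence, there are gauge transformations $g_n$ over $E_3$, with $g_n-1\in L^2_{k+1}(E_3)$, such that $g_n\cdot c_n-c_0$ converges in $L^2_k(E_3)$.*

*Proof.* Fix a smooth proper function $r:V\to[0,\infty)$ with $|dr|\le2$ in the standard metric. Put $\mathcal A_R=\{R\le r\le R+1\}$. Let $\chi_R=\chi(r-R)$, where $\chi:\mathbb R\to[0,1]$ is smooth, equals $0$ near $(-\infty,0]$, and equals $1$ near $[1,\infty)$. Constants $C$ are independent of $n$ and $R$.

*Step 1: a long region of small energy density.* By Lemma 4.3 and local compactness, the functions $v_n$ and their derivatives are uniformly bounded on $E_2$. Pass to a subsequence converging locally uniformly to $v_\infty$. This function is uniformly continuous and integrable, so bounded geometry implies that it tends to $0$ at infinity.

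Choose $R_0$ such that $\{r\ge R_0\}\subset E_4$ and $v_\infty<1/8$ on this set. For each $R\ge R_0$ there is then an $n(R)$ such that
$$v_n<\tfrac14\quad\text{on }\{R_0\le r\le R+1\}\qquad\text{for }n\ge n(R). \tag{6}$$

Where $v_n<1/4$ we have $|\alpha_n|>1/2$. There we define
$$h_n=\bar\alpha_n/|\alpha_n|,\qquad\vartheta_n=-h_n^{-1}dh_n,\qquad x_n=(a_n',\phi_n)=h_n\cdot c_n-c_0 .$$
The imaginary 1-form $\vartheta_n$ is closed. In the gauge $h_n\cdot c_n$, the first spinor component is the real function $|\alpha_n|$. Its covariant derivative has imaginary part $a_n'|\alpha_n|$. Consequently
$$|x_n|^2\le Cv_n. \tag{7}$$

*Step 2: the flux vanishes.* For $n\ge n(R)$, consider the closed 2-form $\kappa_{n,R}=d\chi_R\wedge\vartheta_n$, supported in $\mathcal A_R$. By (6),
$$\kappa_{n,R}-\kappa_{n,R_0}=d\big((\chi_R-\chi_{R_0})\vartheta_n\big),$$
and this primitive is smooth and compactly supported on $V$.

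By truncatability, choose a closed compactly supported form $\omega'$ equal to $\omega$ on $\mathcal A_{R_0}$. Choose $R_1\ge R_0$ with $\operatorname{supp}\omega'\subset\{r<R_1\}$. For $R\ge R_1$ and $n\ge n(R)$, Stokes's theorem gives
$$\int\kappa_{n,R}\wedge\omega=\int\kappa_{n,R_0}\wedge\omega=\int\kappa_{n,R_0}\wedge\omega'=\int\kappa_{n,R}\wedge\omega'=0. \tag{8}$$

*Step 3: the tail estimate.* Fix such $R$ and $n$. Form a line bundle on $V$ from trivial bundles on the inner set $\{r<R+1\}$ and the outer set $\{r>R\}$. Glue them so that a section with outer representative $s$ has inner representative $h_ns$.

Give this bundle the connection $b$ whose inner connection form is $\chi_R\vartheta_n$, and which is trivial in the outer trivialisation for $r\ge R+1$. These prescriptions match, and $F_b=\kappa_{n,R}$.

Define a twisted configuration $c'$ by
$$c'=\begin{cases}c_0+\chi_Rx_n&\text{on }\{r<R+1\},\text{ in the inner trivialisation},\\ c_n&\text{on }\{r\ge R+1\},\text{ in the outer trivialisation}.\end{cases}$$
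It is smooth, and it solves the equations for the *standard* datum outside $\mathcal A_R$.

The expression $\mathcal F(c_0+x)$ is a first-order linear operator applied to $x$, plus a pointwise quadratic term. Since $\mathcal F(c_0+x_n)=0$, on $\mathcal A_R$ we get
$$|\mathcal F(c')|\le C(|x_n|+|x_n|^2)\le C\sqrt{v_n}$$
from (6) and (7). Apply Lemma 3.1 to $c'$. Its topological term vanishes by (8), so
$$\int_{\{r\ge R+1\}}v_n\le C\int_{\mathcal A_R}v_n .$$
Let $n\to\infty$ and then $R\to\infty$. Since $v_\infty$ is integrable,
$$\lim_{R\to\infty}\ \limsup_{n\to\infty}\int_{\{r\ge R\}}v_n=0. \tag{9}$$

*Step 4: convergence near infinity.* By the uniform derivative bound, a point of $E_3$ where $v_n\ge1/4$ is the centre of a ball of fixed radius carrying a definite amount of energy. So (6) and (9) imply that $v_n<1/4$ on all of $\{r\ge R_0\}$ for large $n$. Thus $x_n$ is defined on this whole set. By local compactness it is bounded there in every $C^j$, uniformly in $n$.

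Drop the index $n$, and let $\beta'=h\beta$. The pair $x=(a',\phi)$ satisfies
$$D_{A_0}\phi=-\rho(a')(u+\phi),\qquad\rho(d^+a')=(u\phi^*+\phi u^*+\phi\phi^*)_0,$$
$$|\alpha|\,d^*a'=2\sum_ja'_j\,\partial_j|\alpha|-i\operatorname{Im}\langle P_1\nabla\beta'+P_0\beta',u\rangle .$$
The last equation is the imaginary part of the $u$-component of (1), applied to $u+\phi$.

Because of the $C^j$ bounds, we may regard these as homogeneous linear equations for $x$, with coefficients uniformly bounded in every $C^j$. On successively smaller balls, the first equation gives $\|\phi\|_{L^2_{j+1}}\le C\|x\|_{L^2_j}$. The other two then give the same bound for $\|a'\|_{L^2_{j+1}}$.

Iterate, sum over a uniformly locally finite cover by small balls, and use (7). The result is
$$\|x_n\|^2_{L^2_k(\{r\ge R+1\})}\le C\int_{\{r\ge R\}}v_n\qquad(R\ge R_0).$$
A subsequence of $x_n$ converges smoothly on compact sets. By this estimate and (9), it converges in $L^2_k(\{r\ge R_0+1\})$.

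On the same set, $h_n-1\in L^2_{k+1}$. This holds because $\alpha_n-1$ and $h_n^{-1}dh_n=a_n-a_n'$ lie in $L^2_k$.

*Step 5: patching.* By local compactness, along a subsequence there are gauge transformations $w_n$ on $E_3\cap\{r\le R_0+2\}$ such that $w_n\cdot c_n$ converges smoothly. On $\mathcal A_{R_0+1}$, the function $t_n=w_nh_n^{-1}$ is the phase of $w_n\alpha_n$, so it also converges smoothly.

Fix a large $m$. For $n\ge m$ we can write $t_nt_m^{-1}=e^{\zeta_n}$ with $\zeta_n$ smoothly convergent. Define
$$g_n=\begin{cases}w_nw_m^{-1}&\text{where }r\le R_0+1,\\ e^{(1-\chi_{R_0+1})\zeta_n}\,h_nh_m^{-1}&\text{where }r\ge R_0+1.\end{cases}$$
The two definitions match, $g_n-1\in L^2_{k+1}(E_3)$, and $g_n\cdot c_n-c_0$ converges in $L^2_k(E_3)$. ∎

**Corollary 5.2.** *Every datum on $V$ admits a solution.*

*Proof.* Suppose some datum has none, and join it to the standard datum by a path. Both endpoints are regular: one by Lemma 3.2, the other vacuously. By Lemmas 4.1 and 4.2, we may perturb the path relative to its endpoints so that the parametrised moduli space is a one-manifold, with boundary over the endpoints.

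This one-manifold is compact. To see this, apply Proposition 5.1 on $E_3$ and local compactness on $W\cup(Y\times[0,4])$, and patch over $Y\times[3,4]$. By Lemma 3.2 its boundary is a single point, which is impossible. ∎

## 6. Proof of Theorem D

Suppose $b^+(W)>0$. Choose data on $M$ and $Z$ for which each cone point has a flat neighbourhood $\{|y|<2\}/\Lambda$, disjoint from $E$. Require that on these neighbourhoods $\mu=0$ and $A_0$ is the flat connection of Section 4.

Perturb $\mu$ away from these neighbourhoods as in Lemma 4.2. Then every solution on $M$ or $Z$ has $\Phi\not\equiv0$ and surjective $\mathcal D_c$. We will show that both $M$ and $Z$ carry solutions. This gives $\operatorname{ind}M\ge0$ and $\operatorname{ind}Z\ge0$, contradicting Lemma 4.1.

*Pinching the neck.* Let $\theta(y)\in[0,1]$ be a radial cutoff equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge3/2$. For $0<t<1/2$, remove $\{|y|<t\}/\Lambda$ from both $M$ and $Z$. On the rest of each flat neighbourhood, use the metric
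$$\big(1+\theta(y)\,t^2/|y|^2\big)^2\,|dy|^2 .$$
For $|y|=te^s\le1$, this equals $4t^2\cosh^2\!s\,(ds^2+g_Y)$. The two pieces therefore glue smoothly along $s=0$.

The glued manifold is $V$ with a cylinder inserted along $Y$, and we absorb this cylinder into a collar in $W$. The flat determinant connections and the sections $\mu$ also glue. So each $t$ gives a datum on $V$.

These data satisfy the bounds of Lemma 4.3 uniformly in $t$. The conformal factors are uniformly bounded. The scalar curvature vanishes for $|y|\le1$, because $1+t^2/|y|^2$ is harmonic on $\mathbb R^4\setminus0$, and it is uniformly bounded elsewhere. The determinant curvature and $\mu$ vanish wherever the metric depends on $t$.

As $t\to0$, the data converge smoothly to the chosen data on $M$ and $Z$, away from the cone points.

*The limit.* Take $t_n\to0$, and use Corollary 5.2 to choose solutions $c_n$. Apply Proposition 5.1 on $E_3$ and local compactness elsewhere. Patching over collars and taking a diagonal subsequence gives solutions on $M$ and on $Z$, with the cone points removed.

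By Lemma 4.3 and Fatou's lemma, these limits have $\Phi$ bounded and $F\in L^2$. The limit on the punctured $Z$ satisfies $(a,\Phi-u)|_E\in L^2_k$.

*Removing the singularities.* Lift either limit to the punctured unit ball $B^4\setminus0$, and use the $A_0$-parallel trivialisation. There are cutoffs that vanish for $|y|\le\varepsilon$, equal $1$ for $|y|\ge2\varepsilon$, and have differentials of $L^2$ norm $O(\varepsilon)$. Testing against them shows that $dF=0$ as a distribution on the whole ball.

Hence $F=d\tilde a$ for some $\tilde a\in L^2_1$ with $d^*\tilde a=0$. This form is smooth away from $0$, and $a-\tilde a=d\zeta$ on $B^4\setminus0$. By averaging, we may take $\tilde a$ and $\zeta$ to be $\Lambda$-invariant.

The gauge transformation $e^\zeta$ turns the solution into $(\tilde a,\tilde\Phi)$, with $\tilde\Phi$ bounded. The same cutoffs show that the Dirac equation holds weakly across $0$. The curvature equation shows that $d^+\tilde a$ is bounded, so $\tilde a$ is locally $L^p_1$ for all finite $p$. Elliptic bootstrapping now shows that $(\tilde a,\tilde\Phi)$ is smooth.

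Cutting off $\zeta$ away from the cone point, we obtain solutions on all of $M$ and all of $Z$. This is the required contradiction, and Theorems A–D are proved. ∎

## 7. Irreducible manifolds that are not almost complex

Kotschick [Ko1, Theorem 1] constructed irreducible indefinite four-manifolds with fundamental group $\mathbb Z/2$ that are not almost complex for either orientation. Like him, we use free antiholomorphic involutions. Theorem B lets us add an arbitrary free factor to the group.

**Corollary 7.1.**

1. *A closed four-manifold that is finitely covered by a minimal symplectic four-manifold is irreducible.*
2. *For every finitely presented group $G$, there is a closed irreducible four-manifold with indefinite intersection form and fundamental group $G*\mathbb Z/2$ that is not almost complex for either orientation.*

*Proof.* (1) Let $X\to Q_1\#Q_2$ be the cover, and consider the lifts of the connected sum sphere. Each lift separates $X$, since otherwise $X$ would have an $S^1\times S^3$ summand, contrary to Theorem A. By Theorem B, each lift bounds a contractible domain.

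A lift lying inside such a domain bounds a contractible subdomain of it. So an innermost domain is a component of the preimage of a punctured $Q_i$. It has only one boundary sphere, so it covers with degree one. Hence $Q_i$ is a homotopy sphere.

(2) Gompf's construction [G] gives a symplectic manifold $X_G$ with fundamental group $G$. It is obtained from $\Sigma\times T^2$, with $\Sigma$ a surface of positive genus, by symplectic sums along square-zero tori with $m\ge1$ copies of $K3$. One can use a $K3$ containing two disjoint symplectic square-zero tori whose union has simply connected complement [G].

Let $T'\subset X_G$ be the unused torus in one copy. Then $\pi_1(X_G\setminus T')=G$, and the fundamental group of the boundary of a tubular neighbourhood of $T'$ maps trivially to it. Also $\chi(X_G)=24m$ and $\sigma(X_G)=-16m$.

Choose a real form $\varphi$ of bidegree $(6,4)$ on $\mathbb{CP}^1\times\mathbb{CP}^1$ that is positive at real points and has smooth zero set. The double cover $S=\{z^2=-\varphi\}$ is the simply connected minimal elliptic surface $E(3)$, with $\chi=36$ and $\sigma=-24$. Complex conjugation $\iota$ acts freely on $S$, and there is a Kähler form with $\iota^*\omega=-\omega$. A smooth elliptic fibre $T$ over a non-real point embeds in $S/\iota$.

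Let $Q$ be the fibre sum of $S/\iota$ and $X_G$ along $T$ and $T'$. Van Kampen's theorem gives $\pi_1(Q)=G*\mathbb Z/2$.

The manifold $Q$ is doubly covered by the symplectic sum of $S$ with two copies of $X_G$, along $T$ and $\iota T$. The second copy carries the negative of its symplectic form. Usher [U] proved that a symplectic sum of minimal manifolds along surfaces of positive genus is minimal if neither summand is a sphere bundle. Applying this to each of the sums above shows that the double cover is minimal. So $Q$ is irreducible by (1).

Finally,
$$\chi(Q)+\sigma(Q)=6+8m,\qquad\chi(Q)-\sigma(Q)=30+40m .$$
Both numbers are $2$ modulo $4$, whereas a closed almost complex four-manifold has $\chi+\sigma\equiv0\pmod 4$. The intersection form is indefinite, because $b^\pm=\frac12(\chi\pm\sigma)-1+b_1>0$. ∎
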